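\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\coh}{H}
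\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\V}{V}

\begin{document}

\title[Localization on symplectic resolutions]
{Cohomology and Localization on Quantized Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be a conical symplectic resolution and let $\cD_\lambda$ be
its quantization with period $\lambda\in\coh^2(X,\C)$. We prove that good
$\cD_\lambda$-modules have no higher cohomology whenever the real part of
$\lambda$ is nef. For these periods the Beilinson--Bernstein equivalence
holds exactly when the algebra $A_\lambda$ of global sections has finite
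global dimension. As $X$ varies, this covers every filtered quantization
of $Y$.

We also show that $A_\lambda$ is a simple ring when $\lambda$ is purely
imaginary. In particular, the canonical quantization of a conical
symplectic singularity is simple as soon as the singularity has a
symplectic resolution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $\pi:X\to Y$ be a conical symplectic resolution over $\C$. Each
$\lambda\in\coh^2(X,\C)$ determines a quantization $\cD_\lambda$ of $X$,
whose global sections form a filtered quantization $A_\lambda$ of
$\cO(Y)$. When $X=T^*(G/B)$, the $A_\lambda$ are the minimal primitive
quotients of $U(\mathfrak g)$. Beilinson and Bernstein \cite{BB} proved in
that case that the global sections functor $\Gamma$ is exact when
$\lambda$ is dominant, and is an equivalence when $\lambda$ is also
regular. Finding such a theorem for an arbitrary $X$ is a basic problem
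in the representation theory of the algebras $A_\lambda$; see
\cite{BPW,BL,Lo3}.

The general result known so far is asymptotic. Braden, Proudfoot and
Webster \cite{BPW} show that $\Gamma$ becomes an equivalence after a
sufficiently large multiple of an ample class has been added to
$\lambda$, but this gives no information about a prescribed algebra
$A_\lambda$. Effective results have needed extra structure. They are
available for rational Cherednik algebras of type A \cite{GS,KR}, finite
W-algebras \cite{DK} and hypertoric varieties \cite{BeKu}, among other
examples. McGerty and Nevins \cite{MN2} give a sufficient condition for
exactness when $X$ is presented as a Hamiltonian reduction. Losev
\cite{Lo3} gives a complete answer for quiver varieties of finite and
affine type A, and an exactness theorem when $X$ has a tilting generator
with a summand of rank one.

Our main result needs no assumption on $X$. Periods are normalized so
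that $\lambda=0$ is the canonical quantization; on a cotangent bundle
this corresponds to differential operators on half-forms.

\begin{thm}\label{exact-intro}\emph{[Theorem~\ref{exact}]}
Suppose that $\re\lambda$ is nef. Then $\coh^i(\cM)=0$ for every good
$\cD_\lambda$-module $\cM$ and every $i>0$.
\end{thm}

For $X=T^*(G/P)$ the hypothesis is the analogue of the weakly fair range
of Vogan \cite{Vo}. The r\^ole of regularity is played by global
dimension.

\begin{thm}\label{loc-intro}\emph{[Theorem~\ref{loc}]}
Suppose that $\re\lambda$ is nef. Then $\Gamma$ is an equivalence from
good $\cD_\lambda$-modules to finitely generated $A_\lambda$-modules if
and only if $A_\lambda$ has finite global dimension.
\end{thm}

The nef cones of the various resolutions of $Y$ fill a fundamental domain
for Namikawa's Weyl group. Thus the two theorems apply to all the
algebras in question:

\begin{cor}\label{all-intro}\emph{[Corollary~\ref{all}]}
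Every filtered quantization $A$ of $\cO(Y)$ is the algebra of sections of
a quantized symplectic resolution of $Y$ on which $\Gamma$ is exact and
on which every nonzero finitely generated $A$-module has a nonzero
localization. On that resolution, $\Gamma$ is an equivalence if and only
if $A$ has finite global dimension.
\end{cor}

Our second application concerns ideals. Losev, Mason-Brown and
Matvieievskyi \cite{LMM} define unipotent ideals by means of canonical
quantizations, and their work raises the question whether the canonical
quantization of every conical symplectic singularity is simple. For
covers of nilpotent orbits this is checked by calculations with
infinitesimal characters. General simplicity results, such as \cite{Ti},
concern very generic periods.

\begin{thm}\label{simple-intro}\emph{[Theorem~\ref{simple}]}
If $\re\lambda=0$, then $A_\lambda$ is a simple ring. In particular, the
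canonical quantization $A_0$ is simple.
\end{thm}

The proof of Theorem~\ref{exact-intro} is modelled on the way Levasseur
and Stafford \cite{LS}, following Bezrukavnikov, Braverman and
Positselskii \cite{BBP}, study $\cD(G/U)$. They obtain operators of
negative weight by applying the Fourier transform $F_{w_0}$ to operators
of positive weight. They also use the fact that a module whose
localization vanishes acquires a nonzero localization after a Fourier
transform \cite[Theorem~2.5 and Proposition~2.9]{LS}. For a general $X$
we replace $F_{w_0}$ by passage to the \emph{opposite resolution} $X'$,
whose nef cone is $-\Nef(X)$. A negative translation bimodule on $X$
becomes a positive one on $X'$. We show in Section~\ref{vanishing} that,
if the former had higher cohomology, then some Harish-Chandra bimodule
with proper support would have a nonzero localization on $X'$. The
opposite chamber also underlies the long wall-crossing functor of
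\cite{BL}.

Such a bimodule is excluded in Section~\ref{positivity} by computing one
Chern number in two ways. The algebraic index theorem \cite{BNT}, used as
in the work of Baranovsky and Ginzburg \cite{BG}, identifies it with the
degree of the period on an effective curve. A Frobenius argument, adapted
from Roberts' work on local Chern characters \cite{Ro}, shows that it is
positive.

Two related questions are left open. We do not determine the periods for
which $A_\lambda$ has infinite global dimension, which are conjectured to
form a finite union of hyperplanes \cite{BL,Lo3}. Also,
Theorem~\ref{simple-intro} says nothing about singularities that have no
symplectic resolution.

\section{Preliminaries}\label{prelim}

Here we fix notation and state the results that we take from the
literature. Our general reference is \cite[Sections~2--5]{BPW}.

A \emph{conical symplectic resolution} is a projective birational
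morphism $\pi:X\to Y$, where $(X,\omega)$ is a smooth connected
symplectic variety of dimension $2n$ and $Y=\operatorname{Spec}R$ is
normal. It is equivariant for an action of $\bS=\C^*$ such that $\omega$
has weight $d>0$ and $R$ is nonnegatively graded, with $R_0=\C$. The
variety $Y$ is Gorenstein with rational singularities, and $\pi$ is an
isomorphism over its smooth locus. Moreover, $\pi$ is semismall
\cite{Ka}:
\begin{equation}\label{semismall}
\dim\{y\in Y:\dim\pi^{-1}(y)\ge j\}\ \le\ 2n-2j .
\end{equation}
Consequently, a closed subset $Z\subseteq Y$ satisfies
\begin{equation}\label{codim}
\codim_X\pi^{-1}(Z)\ \ge\ n-\tfrac12\dim Z .
\end{equation}
Set $P=\coh^2(X,\C)=\operatorname{Pic}(X)\otimes\C$. Real parts are taken
with respect to $P_\R=\coh^2(X,\R)$, and $\Nef(X)\subseteq P_\R$ is the
cone of classes that are nonnegative on all complete curves.

The $\bS$-equivariant quantizations $\cQ_\lambda$ of $X$ over $\C[[h]]$,
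with $h$ of weight $d$, are classified by their periods $\lambda\in P$
\cite{BK,Lo1}. Put $\hbar=h^{1/d}$ and
$\cD_\lambda=\cQ_\lambda[\hbar^{\pm1}]$. Then
$A_\lambda=\coh^0(X,\cD_\lambda)^\bS$ is a filtered algebra with
$\gr A_\lambda=R$. We write $\overline X$ for $(X,-\omega)$. The sheaf
$\cD_\lambda^\op$ is the quantization of $\overline X$ with period
$-\lambda$, and $\cD_\lambda\boxtimes\cD_\mu^\op$ is the quantization of
$X\times\overline X$ with period $(\lambda,-\mu)$.

An equivariant $\cD_\lambda$-module $\cM$ is \emph{good} if it has a
coherent equivariant $\cQ_\lambda[\hbar]$-lattice $\cM_\circ$. We then
set $\gr\cM=\cM_\circ/\hbar\cM_\circ$. The support of $\gr\cM$ is
independent of the lattice and is coisotropic \cite{Ga}. Fix a finite
cover of $X$ by $\bS$-stable affine open sets, and let $C^\bullet(\cM)$
be the $\bS$-invariant part of the \v Cech complex of $\cM$. This is an
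exact functor of $\cM$. Its cohomology is written $\coh^i(\cM)$, and
$\Gamma=\coh^0$. The left adjoint of $\Gamma$ is
$\Loc M=\cD_\lambda\otimes_{A_\lambda}M$.

For a finitely generated $A_\lambda$-module $M$, let $\V(M)\subseteq Y$
be the support of $\gr M$ for a good filtration. Then $\Loc M$ is
supported in $\pi^{-1}\V(M)$. A lattice in $\cM$ gives a complete
filtration of $C^\bullet(\cM)$ whose associated graded complex is the
\v Cech complex of $\gr\cM$. It follows that $\coh^i(\cM)$ has a good
filtration for which
\begin{equation}\label{subquotient}
\gr\coh^i(\cM)\ \text{ is a subquotient of }\ \coh^i(X,\gr\cM).
\end{equation}

Let $L$ be a line bundle with $c_1(L)=\chi$. After choosing a
linearization, $L$ has a unique equivariant quantization
$\cT_{\lambda+\chi,\lambda}$, which is an invertible
$(\cD_{\lambda+\chi},\cD_\lambda)$-bimodule with inverse
$\cT_{\lambda,\lambda+\chi}$ \cite[Section~5.1]{BPW}. This fixes our
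normalization of the period. An $(A_\lambda,A_\mu)$-bimodule $M$ is
\emph{Harish-Chandra} if it has a bimodule filtration, bounded below,
such that the two actions of $R$ on $\gr M$ agree and $\gr M$ is finitely
generated. By \eqref{subquotient}, the bimodules
$\coh^i(\cT_{\lambda,\mu})$ and their quotients are Harish-Chandra.

\begin{thm}\label{asymptotic}\cite[Corollary~B.1]{BPW}
Let $\lambda\in P$ and let $\eta$ be the class of an ample line bundle.
For all integers $j\gg0$, the functors $\Gamma$ and $\Loc$ are inverse
equivalences for the period $\lambda+j\eta$. \qed
\end{thm}

\begin{lem}\label{serre}
Let $\eta$ be the class of an ample line bundle. Write
$\cM\langle j\rangle=\cT_{\lambda+j\eta,\lambda}\otimes_{\cD_\lambda}\cM$
and $B_j=\Gamma(\cT_{\lambda+j\eta,\lambda})$.
\begin{enumerate}
\item If $\cM$ is good and $j\gg0$, then $\cM\langle j\rangle$ has no
higher cohomology and $\cM$ is a quotient of a finite direct sum of
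copies of $\cT_{\lambda,\lambda+j\eta}$.
\item A finitely generated $A_\lambda$-module $M$ satisfies $\Loc M=0$ if
and only if $B_j\otimes_{A_\lambda}M=0$ for all $j\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $j\gg0$ the sheaf $\gr\cM\langle j\rangle$ is globally generated
and has no higher cohomology. Its sections therefore lift, and the lifts
generate $\cM\langle j\rangle$ by Nakayama's lemma. Now use
\eqref{subquotient} and tensor with the inverse bimodule.

(2) Localize a finite presentation of $M$ and apply (1) to the kernel and
image of the resulting map of free modules. This gives
$\Gamma((\Loc M)\langle j\rangle)\cong B_j\otimes M$ for $j\gg0$. By (1),
these sections generate $(\Loc M)\langle j\rangle$.
\end{proof}

Next we recall how the different resolutions of $Y$ are related. Let
$\bX_P\to P$ be the universal Poisson deformation of $X$. It is
topologically trivial, and the class of the symplectic form on the fibre
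over $\chi$ is $\chi$. Its affinization $\bY_P$ is flat over $P$, with
fibre $Y$ over $0$. Line bundles on $X$ extend equivariantly to $\bX_P$.
The $\cD_\lambda$ are the specializations of one quantization of
$\bX_P$, whose algebra of sections $\bA_P$ is a filtered $\C[P]$-algebra
with $\gr\bA_P=\cO(\bY_P)$.

\begin{thm}\label{chambers}
\emph{(\cite{Na}; \cite[Sections~2.2, 2.3 and~3.3]{BPW};
\cite[Section~3]{Lo2})}
There is a finite set of rational linear hyperplanes in $P_\R$ such that
$\Nef(X)$ is one of its closed chambers. For each closed chamber $C$
there exist:
\begin{enumerate}
\item a conical symplectic resolution $X_C\to Y$ and a linear isomorphism
$\iota$ from $P$ to $P'=\coh^2(X_C,\C)$, defined over $\Q$, such that
$\iota(C)=\Nef(X_C)$;
\item a filtered isomorphism $F_C:\bA_P\to\bA_{P'}$ lying over $\iota$.
Its associated graded map is a Poisson isomorphism
$\bY_P\cong\bY_{P'}$ that is the identity on $Y$.
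\end{enumerate}
Furthermore, every filtered quantization of $R$ is isomorphic to some
$A_\lambda$. \qed
\end{thm}

In particular, $F_C$ identifies $A_\lambda$ with the algebra attached to
the period $\iota\lambda$ on $X_C$.

Finally, we need the Riemann--Roch theorem for deformation quantizations.
Chern characters are taken in singular cohomology with supports.

\begin{thm}\label{index}\emph{(\cite{BNT,NT}; see also \cite{BG})}
Let $W$ be a conical symplectic resolution of dimension $2m$, and let
$\cQ$ be its quantization with period $\nu$. Let $\cE$ be a coherent
$\cQ$-module without $h$-torsion, supported on a closed subset $Z$. Then
the components of degree greater than $2m$ of
\[
\ch(\cE/h\cE)\,\widehat A(W)\,e^{-\nu}\ \in\ \coh^*_Z(W,\C)
\]
are zero. \qed
\end{thm}

This form of the statement is read off from the local Riemann--Roch
theorem of \cite{BNT} as follows. The perfect complex $\cE$ has a Chern
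character in negative cyclic homology with supports in $Z$. The trace
density map sends that group to
$\prod_{i\ge0}\coh_Z^{2m-2i}(W,\C((h)))$. The theorem identifies the
image of the Chern character, in the periodic theory, with the class
displayed above. The usual term $[\omega]/h$ is absent from the exponent
because $\omega$ is exact. The sign of $\nu$ is the one that makes the
class invariant under tensoring with translation bimodules.

\begin{cor}\label{slope}
In this notation, let $\cM$ be a good module whose support $Z$ has
dimension $m$, and let $\cF=\gr\cM$ for any lattice. Then
$\ch_{m+1}(\cF)=\nu\cup\ch_m(\cF)$ in $\coh_Z^{2m+2}(W,\C)$.
\end{cor}

\begin{proof}
Take $\cE=\cM_\circ$. Then $\cE/h\cE$ has a filtration with $d$ factors
isomorphic to $\cF$. Since $\ch_i(\cF)=0$ for $i<m$, and $\widehat A(W)$
has no component of degree two, the result is the case of degree $2m+2$
in Theorem~\ref{index}.
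\end{proof}

\section{Positivity of the period}\label{positivity}

The aim of this section is to show that a Harish-Chandra bimodule with
proper support can have a nonzero localization only if the period is
positive on some curve. We start with a purely commutative lemma.

\begin{lem}\label{frobenius}
Let $f:V\to T$ be a projective birational morphism of complex varieties,
with $V$ smooth and irreducible of dimension $e$ and $T$ affine. Assume
that all fibres of $f$ have dimension at most one. Let $\cF\ne0$ be a
globally generated coherent sheaf on $V$ such that $f(\Supp\cF)$ is
finite. Then $\int_V\ch_e(\cF)>0$.
\end{lem}

\begin{proof}
The support of $\cF$ is complete, so we may regard $\cF$ as a sheaf on a
smooth projective compactification $\overline V$ of $V$. Spread out $f$,
$\overline V$, a surjection $\cO_V^{\oplus b}\to\cF$ and a finite locally
free resolution of $\cF$ on $\overline V$ over a finitely generated
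subring of $\C$. Specialize at a general closed point. The hypotheses and
the Chern number are preserved, so we may work over an algebraically
closed field $k$ of characteristic $p>0$.

For $q=p^r$, let $\cF_q$ be the pullback of $\cF$ by the $r$-th power of
the absolute Frobenius morphism. This morphism is flat on $\overline V$,
and it multiplies $\ch_i$ by $q^i$. Hence the Riemann--Roch theorem gives
\begin{equation}\label{rr}
h^0(\cF_q)-h^1(\cF_q)\ =\ q^e\int\ch_e(\cF)+O(q^{e-1}).
\end{equation}

We first bound $h^1$. Choose an ideal $I\subset\cO(T)$ of finite
colength, with $s$ generators say, that kills $\cF$. The $q$-th powers of
these generators kill $\cF_q$, and hence so does $I^{sq}$. Since $\cF_q$
is a quotient of $\cO_V^{\oplus b}$ and $\coh^2(V,-)$ vanishes on
coherent sheaves, $\coh^1(V,\cF_q)$ is a quotient of
$(E/I^{sq}E)^{\oplus b}$, where $E=\coh^1(V,\cO_V)$. As $f$ is
birational, $E$ is a finitely generated $\cO(T)$-module of dimension less
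than $e$. Therefore $h^1(\cF_q)=O(q^{e-1})$.

Now pick a closed point $x\in\Supp\cF$ and a surjection $\cF\to k(x)$.
Some global section of $\cF$ maps to $1$. Pulling back, we obtain a map
$\cF_q\to\cO_V/\fm_x^q$ under which a global section maps to $1$. Thus
$h^0(\cF_q)$ is at least the dimension of the image of $\cO(T)$ in
$\cO_V/\fm_x^q$. Write a regular system of parameters at $x$ as
$z_i=a_i/g$, with $a_i,g\in\cO(T)$, and let $\beta$ be the order of $g$
at $x$. If $\Phi\ne0$ is a polynomial of degree at most $j$, then
$g^j\Phi(z_1,\dots,z_e)$ lies in $\cO(T)$ and has order at most
$j(\beta+1)$ at $x$. Consequently
\[
h^0(\cF_q)\ \ge\ \binom{j+e}{e}\qquad\text{whenever }\ j(\beta+1)<q .
\]
Letting $q\to\infty$ in \eqref{rr} gives
$\int\ch_e(\cF)\ge 1/(e!\,(\beta+1)^e)$.
\end{proof}

A Harish-Chandra $(A_\lambda,A_\mu)$-bimodule $M$ can be localized in two
ways. We keep the notation $\Loc M$ for its localization on $X$ as a left
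$A_\lambda$-module. We write $\Loc^{(2)}M$ for its localization on
$X\times\overline X$ as an $A_\lambda\otimes A_\mu^\op$-module.

\begin{prop}\label{curve}
Let $M$ be a Harish-Chandra $(A_\lambda,A_\mu)$-bimodule such that
$\V(M)\ne Y$ and $\Loc^{(2)}M\ne0$. Then there is an effective
combination $\gamma$ of complete curves in $X$ such that
$\langle\lambda,\gamma\rangle$ is a positive rational number.
\end{prop}

\begin{proof}
Set $W=X\times\overline X$. Give $\Loc^{(2)}M$ the lattice generated by a
finite generating set of $M$. Then $\cF=\gr\Loc^{(2)}M$ is a nonzero
globally generated sheaf on $W$. Its support $Z$ is coisotropic and lies
in $X\times_YX$, which has dimension at most $2n$ by \eqref{semismall}.
Hence $Z$ has pure dimension $2n$, and Corollary~\ref{slope} gives
\begin{equation}\label{slope-eq}
\ch_{2n+1}(\cF)=(\lambda,-\mu)\cup\ch_{2n}(\cF)
\quad\text{in }\ \coh^*_Z(W,\C).
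\end{equation}

We will restrict this identity to a subvariety satisfying the hypotheses
of Lemma~\ref{frobenius}. Let $S\subseteq\V(M)$ be the image of $Z$ in
$Y$, and put $t=\dim S<2n$. Choose a component $\Sigma$ of $Z$ that maps
onto a $t$-dimensional component $S_0$ of $S$. If $k$ is the dimension of
$\pi^{-1}(y)$ for general $y\in S_0$, then
\[
2n=\dim\Sigma\le t+2k\le 2n
\]
by \eqref{semismall}. Thus $t=2n-2k$ and $k\ge1$. Moreover, for general
$y\in S_0$, the fibre of $\Sigma$ over $y$ contains a product
$\Lambda_1\times\Lambda_2$ of two $k$-dimensional components of
$\pi^{-1}(y)$. Over a general point of any other $t$-dimensional
component of $S$, the fibre of $\pi$ has dimension at most $k$, again by
\eqref{semismall}.

Embed $Y$ in an affine space and fix a very ample linear system on $X$.
Let $V_1\subset X$ be the intersection of the preimages of $t$ general
affine hyperplanes with $k-1$ general members of the linear system. Let
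$V_2\subset X$ be the intersection of $k$ further general members, and
set $V=V_1\times V_2$. All these divisors move in systems without base
points. We may therefore assume that:
\begin{enumerate}
\item[(a)] $V$ is smooth of pure dimension $2n+1$, and each of its
components meets the locus where $\pi\times\pi$ is an isomorphism;
\item[(b)] the local equations of $V$ form a regular sequence on $\cF$;
\item[(c)] the $t$ hyperplanes cut $S$ in a finite set of general points
$y$ of its $t$-dimensional components, at least one of which lies on
$S_0$;
\item[(d)] for each such $y$, the set $V_1\cap\pi^{-1}(y)$ has dimension
at most one and the set $V_2\cap\pi^{-1}(y)$ is finite.
\end{enumerate}
Since $\Lambda_1$ and $\Lambda_2$ are projective of dimension $k$, the
variety $V$ meets $\Lambda_1\times\Lambda_2$. Hence $\cF|_V\ne0$.

By (c), $\cF|_V$ is supported over finitely many points $(y,y)$ of
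$Y\times Y$. By (d) and semicontinuity, these points have an affine open
neighbourhood over which the fibres of $V\to Y\times Y$ have dimension at
most one. By (a), Lemma~\ref{frobenius} applies over this neighbourhood
to each component of $V$ that meets $Z$. So
$\int_V\ch_{2n+1}(\cF|_V)$ is a positive rational number.

By (b), we may restrict \eqref{slope-eq} to $V$. The set $Z\cap V$ is
compact, and integration yields
\[
\int_V\ch_{2n+1}(\cF|_V)=\langle(\lambda,-\mu),\gamma_0\rangle,
\]
where $\gamma_0$ is the effective one-dimensional cycle of $\cF|_V$. By
(d), the second projection contracts every curve in $\gamma_0$. Hence the
image $\gamma$ of $\gamma_0$ under the first projection has the required
property.
\end{proof}

We will use the proposition in the following one-sided form.

\begin{cor}\label{invisible}
Suppose that $-\re\lambda$ is nef and let $\eta$ be the class of an ample
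line bundle. For all $N\gg0$, every Harish-Chandra
$(A_\lambda,A_{\lambda-N\eta})$-bimodule $M$ with $\V(M)\ne Y$ satisfies
$\Loc M=0$.
\end{cor}

\begin{proof}
By Theorem~\ref{asymptotic}, for $N\gg0$ the functor $\Gamma$ is an
equivalence on $\overline X$ for all the periods $-\lambda+(N+j)\eta$
with $j\ge0$. Fix such an $N$. Define $B_j$ as in Lemma~\ref{serre}, and
let $\overline B_j$ be the corresponding bimodule for the period
$-\lambda+N\eta$ on $\overline X$. The functor $\overline B_j\otimes-$ is
the composite of $\Loc$, a translation and $\Gamma$. So $\overline B_j$
is an invertible bimodule.

Proposition~\ref{curve} shows that $\Loc^{(2)}M=0$. Ample line bundles on
$X$ have no higher cohomology, because the canonical bundle is trivial.
Hence the K\"unneth formula identifies the bimodule of
Lemma~\ref{serre} for $X\times\overline X$ and $(\eta,\eta)$ with
$B_j\otimes_\C\overline B_j$. Part (2) of that lemma now gives
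\[
\overline B_j\otimes_{A^\op_{\lambda-N\eta}}(B_j\otimes_{A_\lambda}M)=0
\qquad\text{for }j\gg0 .
\]
Therefore $B_j\otimes M=0$ for $j\gg0$, and so $\Loc M=0$.
\end{proof}

\section{The cohomology of translation bimodules}\label{vanishing}

In this section we prove Theorem~\ref{exact-intro}. In view of
Lemma~\ref{serre}, the essential case is that of a quantized antiample
line bundle. We first show how Ext groups detect a nonzero localization.

\begin{lem}\label{depth}
Write $A=A_\lambda$. Let $\cT$ be a good $\cD_\lambda$-module such that
$\gr\cT$ is a line bundle. Let $M$ be a finitely generated $A$-module
with $\codim_X\pi^{-1}\V(M)\ge c$. Then
$\Ext^j_A(M,C^\bullet(\cT))=0$ for $j<c$. If $\Loc M=0$, this also holds
for $j=c$.
\end{lem}

\begin{proof}
The complex $C^\bullet(\cT)$ lies in nonnegative degrees. So it suffices
to prove the assertions with $C^\bullet(\cT)$ replaced by
$T=\cT(U)^\bS$, where $U$ is an $\bS$-stable affine open set. The algebra
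$D=\cD_\lambda(U)^\bS$ has a complete filtration with $\gr D=\cO(U)$, and
$\gr T$ is an invertible $\cO(U)$-module. We use the standard comparison
of Tor and Ext groups with those of the associated graded modules
\cite[Appendices~III and~IV]{Bj}.

Set $N_q=\Tor_q^A(D,M)$. Then $\gr N_q$ is a subquotient of
$\Tor_q^R(\cO(U),\gr M)$, so its support has codimension at least $c$. As
$U$ is smooth, $\Ext^p_{\cO(U)}(\gr N_q,\gr T)=0$ for $p<c$. Hence
$\Ext_D^p(N_q,T)=0$ for $p<c$. The spectral sequence
\[
\Ext_D^p(N_q,T)\ \Longrightarrow\ \Ext_A^{p+q}(M,T)
\]
shows that $\Ext_A^j(M,T)=0$ for $j<c$ and that
$\Ext_A^c(M,T)=\Ext_D^c(N_0,T)$. Finally, $N_0=(\Loc M)(U)^\bS$.
\end{proof}

The hyperplanes in Theorem~\ref{chambers} are linear, so $C=-\Nef(X)$ is
a closed chamber. We call $X'=X_C$ the \emph{opposite resolution}. Thus
\begin{equation}\label{opposite}
\iota(\Nef(X))=-\Nef(X').
\end{equation}
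We use $F_C$ to identify $A_\mu$ with the algebra of period $\iota\mu$ on
$X'$, and we write $\Loc'$ for localization on $X'$.

Fix $\lambda\in P$ and an ample line bundle $L$ on $X$, with class
$\chi$. Let $\bX$ be the pullback of $\bX_P$ along the map $\C\to P$,
$z\mapsto z\chi$, and let $\bY$ be its affinization. The periods
$\lambda+z\chi$ define a quantization of $\bX$. Its algebra of sections
$\bA$ contains $z$ as a central element, and
\[
\gr\bA=\cO(\bY),\qquad \bA/z\bA=A_\lambda .
\]
Define $\bX'$ and its quantization in the same way, starting from $X'$,
$\iota\chi$ and $\iota\lambda$. By Theorem~\ref{chambers}, they have the
same affinization $\bY$ and the same algebra of sections $\bA$. The
discussion of good modules and translation bimodules in
Section~\ref{prelim} applies to these families as well
\cite[Section~5.1]{BPW}.

Let $\cL$ be the extension of $L$ to $\bX$. For $N>0$, let $\bT$ be the
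quantization of $\cL^{-N}$. It is a bimodule on which $z$ acts centrally
and injectively, and $\bT/z\bT=\cT_{\lambda,\lambda+N\chi}$. The next
result is our substitute for the isomorphism
$F_{w_0}:\cD(G/U)^\mu\to\cD(G/U)^{w_0(\mu)}$ used in \cite{LS}.

\begin{prop}\label{fourier}
There is a quantized line bundle $\bT'$ on $\bX'$ such that
$\coh^i(\bT')=0$ for $i>0$ and $\Gamma(\bT)\cong\Gamma(\bT')$ as left
$\bA$-modules.
\end{prop}

\begin{proof}
For $z\ne0$, the symplectic form on the fibre $\bX_z$ has class
$z\,c_1(\cL)$. Since $\cL$ is relatively ample and a holomorphic two-form
vanishes on every curve, $\bX_z$ contains no complete curve. Thus
$\bX_z\to\bY_z$ is an isomorphism. The same holds for $\bX'_z$, because
$-\iota\chi$ is ample. It follows that $\bX\to\bY$ and $\bX'\to\bY$ are
isomorphisms over $U=\bY\smallsetminus\operatorname{Sing}(Y)$. The
complement of $U$ has codimension at least two in $\bX$ and in $\bX'$,
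and at least three in $\bY$. The variety $\bY$ is Cohen--Macaulay, since
it is smooth away from the Cohen--Macaulay Cartier divisor $Y$. Therefore
\begin{equation}\label{h1}
\coh^1(U,\cO_U)=0 .
\end{equation}

Extend $\cL|_U$ to an equivariant line bundle $\cL'$ on the smooth
variety $\bX'$. On $\bX'_1=\bX_1$, its first Chern class is the class of
the symplectic form. Hence $c_1(\cL'|_{X'})=\iota\chi$. By
\eqref{opposite}, the restriction of $\cL'^{-N}$ to $X'$ is ample, and so
it has no higher cohomology. Thus multiplication by $z$ is surjective on
the finitely generated graded $\cO(\bY)$-module
$\coh^i(\bX',\cL'^{-N})$ for $i>0$, and this module is zero. By
\eqref{subquotient}, the quantization $\bT'$ of $\cL'^{-N}$ has no higher
cohomology.

The two quantized structure sheaves agree on $U$, where both are obtained
by microlocalizing the Rees algebra of $\bA$. The lattices of $\bT|_U$
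and $\bT'|_U$ are locally free left modules of rank one over this sheaf,
and they agree modulo $\hbar$. The obstruction to lifting an isomorphism
from order $\hbar^j$ to order $\hbar^{j+1}$ lies in the group \eqref{h1}.
So lifts exist, and they can be chosen equivariant because $\bS$ is
reductive. Hence $\bT|_U\cong\bT'|_U$.

Finally, for a line bundle on $\bX$ or $\bX'$, restriction to $U$ is
bijective on $\coh^0$ and injective on $\coh^1$. By induction on $j$ and
the five lemma, it is bijective on the sections of our lattices modulo
$\hbar^j$. Passing to the limit gives $\Gamma(\bT)\cong\Gamma(\bT')$.
\end{proof}

We can now show that higher cohomology on $X$ produces a small bimodule
with a nonzero localization on $X'$. No assumption on $\lambda$ is needed
for this.

\begin{prop}\label{visible}
Let $N>0$ and $\cT=\cT_{\lambda,\lambda+N\chi}$. Suppose that
$\coh^i(\cT)\ne0$ for some $i>0$. Then there exists a Harish-Chandra
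$(A_\lambda,A_{\lambda+N\chi})$-bimodule $M$ with $\V(M)\ne Y$ and
$\Loc'M\ne0$.
\end{prop}

\begin{proof}
Write $A=A_\lambda$ and $B=\Gamma(\bT)/z\Gamma(\bT)$, and set
$\cT'=\bT'/z\bT'$. By Proposition~\ref{fourier},
\begin{equation}\label{B}
B\ \cong\ C^\bullet(\cT')
\end{equation}
in the derived category of left $A$-modules. On the other hand, $B$ is a
sub-bimodule of $\Gamma(\cT)$. Let $K$ be the cone of
$B\to C^\bullet(\cT)$. Its cohomology modules are
\[
K^0=\Gamma(\cT)/B,\qquad K^j=\coh^j(\cT)\quad(j>0).
\]
They are Harish-Chandra bimodules and, by hypothesis, not all zero.

Put $E^0=0$ and $E^j=\coh^j(\bT)$ for $j>0$. Let $E^j[z]$ be the kernel
of $z$ on $E^j$. The long exact cohomology sequence gives exact sequences
\begin{equation}\label{ses}
0\longrightarrow E^j/zE^j\longrightarrow K^j\longrightarrow
E^{j+1}[z]\longrightarrow0\qquad(j\ge0).
\end{equation}
All positive-dimensional fibres of $\bX\to\bY$ lie over $Y$. So
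\eqref{semismall} and \eqref{subquotient} imply that
$\dim\V(E^j)\le2n-2j$ for $j>0$. Hence
\begin{equation}\label{dimK}
\dim\V(K^j)\ \le\ 2n-2\max(j,1).
\end{equation}
Let $\delta=\max_j\dim\V(K^j)$ and $c=\lceil n-\delta/2\rceil$; note that
$c\ge1$. Let $i$ be minimal such that $K^i\ne0$, and put $M=K^i$. Then
$\V(M)\neq Y$. By \eqref{codim}, the preimages of $\V(M)$ in $X$ and in
$X'$ have codimension at least $c$.

Assume, for a contradiction, that $\Loc'M=0$. Consider the exact sequence
\[
\Ext_A^j(M,C^\bullet(\cT))\longrightarrow\Ext_A^j(M,K)
\longrightarrow\Ext_A^{j+1}(M,B).
\]
For $j<c$, the first term is zero by Lemma~\ref{depth} applied on $X$.
The third is zero by \eqref{B} and Lemma~\ref{depth} applied on $X'$.
Since $\Ext_A^i(M,K)=\Hom_A(M,M)\ne0$, we conclude that $i\ge c$.

Now choose $j$ with $\dim\V(K^j)=\delta$. Then $j\ge i\ge c$, so
\eqref{dimK} gives
\[
\delta\le 2n-2j\le2n-2c\le\delta .
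\]
Thus $j=c$ and $\delta=2n-2c$. As $\dim\V(E^{c+1})<\delta$, the sequence
\eqref{ses} shows that $E^c/zE^c$ is nonzero of dimension $\delta$. But
$\dim\V(E^c)\le\delta$, and the $\delta$-dimensional characteristic cycle
is additive on modules of dimension at most $\delta$. Therefore $E^c[z]$
and $E^c/zE^c$ have the same cycle, and $E^c[z]\ne0$. By \eqref{ses},
this forces $K^{c-1}\ne0$, which contradicts $i\ge c$.
\end{proof}

\begin{thm}\label{exact}
Suppose that $\re\lambda$ is nef. Then $\coh^i(\cM)=0$ for all good
$\cD_\lambda$-modules $\cM$ and all $i>0$. Consequently $\Gamma$ is
exact, and $\Gamma(\Loc M)\cong M$ for every finitely generated
$A_\lambda$-module $M$.
\end{thm}

\begin{proof}
By \eqref{opposite}, the class $-\re(\iota\lambda)$ is nef on $X'$. As we
saw in the proof of Proposition~\ref{fourier}, $\eta=-\iota\chi$ is the
class of an ample line bundle on $X'$. Since
$\iota(\lambda+N\chi)=\iota\lambda-N\eta$, Corollary~\ref{invisible}
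applied on $X'$ shows that, for $N\gg0$, no bimodule has the properties
listed in Proposition~\ref{visible}. Hence $\cT_{\lambda,\lambda+N\chi}$
has no higher cohomology for $N\gg0$.

Given $\cM$, Lemma~\ref{serre}(1) provides an exact sequence of good
modules
\[
0\longrightarrow\cM_1\longrightarrow
\cT_{\lambda,\lambda+N\chi}^{\oplus b}\longrightarrow\cM\longrightarrow0
\]
with $N$ as large as we wish. Thus $\coh^i(\cM)\cong\coh^{i+1}(\cM_1)$
for $i>0$. The \v Cech complexes have bounded length, so the first
assertion follows by descending induction on $i$. The map
$M\to\Gamma(\Loc M)$ is now a morphism of right exact functors that is
bijective for $M=A_\lambda$. It is therefore always bijective.
\end{proof}

\begin{rem}\label{dominant}
The hypothesis was used only to exclude the conclusion of
Proposition~\ref{curve} on $X'$. So Theorem~\ref{exact} holds under the
following weaker condition: $\langle\lambda,\gamma\rangle$ is not a
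negative rational number for any $\gamma\in\coh_2(X,\Q)$ that is
nonnegative on $\Nef(X)$.
\end{rem}

\begin{example}
Let $X=T^*\mathbb P^1$ and identify $P$ with $\C$ by means of the degree.
The line bundle $\cO(a)$ on the zero section quantizes for the period
$\lambda=a+1$, which is the value of $\int\ch_2$ predicted by
Corollary~\ref{slope}. It is globally generated exactly when
$\lambda\ge1$. It has nonzero $\coh^1$ when $\lambda\le-1$, so the
hypothesis of Theorem~\ref{exact} cannot be omitted.
\end{example}

\section{The structure of $A_\lambda$}\label{structure}

We now deduce the remaining results from the introduction. The link
between finite global dimension and localization comes from Grothendieck
duality, as it does in the derived localization theorem of McGerty and
Nevins for Hamiltonian reductions \cite{MN1}.

\begin{lem}\label{duality}
Let $\chi$ be the class of an ample line bundle $L$. Write $A=A_\lambda$,
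$\cT=\cT_{\lambda,\lambda+\chi}$ and
$B=\Gamma(\cT_{\lambda+\chi,\lambda})$. Regard $B$ as a right $A$-module.
Then the pairing $\cT\otimes\cT_{\lambda+\chi,\lambda}\to\cD_\lambda$
induces isomorphisms $\coh^i(\cT)\cong\Ext_A^i(B,A)$ for all $i$.
\end{lem}

\begin{proof}
Since $L$ and $\cO_X$ have no higher cohomology, $\gr B=\coh^0(X,L)$ and
$C^\bullet(\cD_\lambda)$ is a resolution of $A$. Choose a filtered
resolution $G_\bullet\to B$ by finitely generated free modules such that
$\gr G_\bullet$ resolves $\gr B$. The pairing defines a morphism of
complete filtered complexes
\[
C^\bullet(\cT)\longrightarrow\Hom_A(G_\bullet,C^\bullet(\cD_\lambda)).
\]
Its associated graded morphism represents the natural map
\[
\mathrm R\!\Hom_X(L,\cO_X)\longrightarrow
\mathrm R\!\Hom_Y(\mathrm R\pi_*L,\mathrm R\pi_*\cO_X).
\]
This is an isomorphism by Grothendieck duality, because $\pi$ is crepant
and $\mathrm R\pi_*\cO_X=\cO_Y$. Hence the filtered morphism is a
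quasi-isomorphism.
\end{proof}

\begin{thm}\label{loc}
Suppose that $\re\lambda$ is nef. Then $\Gamma$ and $\Loc$ are inverse
equivalences between good $\cD_\lambda$-modules and finitely generated
$A_\lambda$-modules if and only if $A_\lambda$ has finite global
dimension.
\end{thm}

\begin{proof}
Suppose first that $A=A_\lambda$ has finite global dimension, and use the
notation of Lemma~\ref{duality}. That lemma and Theorem~\ref{exact} give
$\Ext_A^i(B,A)=0$ for $i>0$. Since $B$ is finitely generated of finite
projective dimension, it is projective. Also
$\Hom_A(B,A)=\Gamma(\cT)$. So the dual basis lemma provides $b_r\in B$
and $t_r\in\Gamma(\cT)$ such that the element $\sum_rb_rt_r$ of
$A_{\lambda+\chi}$ acts as the identity on $B$. Now $B$ is a faithful
left $A_{\lambda+\chi}$-module, because $\gr B$ is a nonzero torsion-free
$R$-module. Therefore $\sum_rb_rt_r=1$.

It follows that every local section $t$ of $\cT$ equals
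$\sum_r(tb_r)t_r$, so $\cT$ is generated by $\Gamma(\cT)$. This holds for
every ample $L$. By Lemma~\ref{serre}(1), every good module is generated
by its global sections. Hence $\Gamma$ kills no nonzero good module. By
Theorem~\ref{exact}, $\Gamma$ kills the kernel and cokernel of
$\Loc\Gamma(\cM)\to\cM$. That map is therefore an isomorphism, and the
two functors are inverse equivalences.

Conversely, suppose that they are inverse equivalences, and let $M$ and
$M'$ be finitely generated $A$-modules. For an $\bS$-stable affine open
set $U$, put $D=\cD_\lambda(U)^\bS$. As $\Loc$ is exact, $D$ is a flat
right $A$-module. So
\[
\Ext_A^p(M,D\otimes_AM')\cong\Ext_D^p(D\otimes_AM,D\otimes_AM').
\]
This is zero for $p>2n$, since $\gr D$ is regular of dimension $2n$. By
Theorem~\ref{exact}, $C^\bullet(\Loc M')$ is a resolution of $M'$ by
finite sums of modules $D\otimes_AM'$. Its length $s$ depends only on the
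chosen cover. Thus $\Ext_A^p(M,M')=0$ for $p>2n+s$.
\end{proof}

\begin{cor}\label{all}
Let $A$ be a filtered quantization of $\cO(Y)$. Then there exist a
conical symplectic resolution $X_1\to Y$ and a period $\lambda_1$ on
$X_1$ such that:
\begin{enumerate}
\item $A\cong A_{\lambda_1}$;
\item $\Gamma$ is exact on good $\cD_{\lambda_1}$-modules, and
$\Loc M\ne0$ for every finitely generated $A$-module $M\ne0$;
\item $\Gamma$ is an equivalence if and only if $A$ has finite global
dimension.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{chambers}, $A\cong A_\lambda$ for some $\lambda\in P$.
Choose a closed chamber $C$ containing $\re\lambda$, and take $X_1=X_C$
and $\lambda_1=\iota\lambda$. Then $\re\lambda_1$ is nef, so
Theorems~\ref{exact} and~\ref{loc} apply.
\end{proof}

Simplicity is proved along the lines of \cite[Proposition~3.1]{LS}: the
factor by a nonzero ideal has zero localization, while localization
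detects nonzero modules.

\begin{thm}\label{simple}
If $\re\lambda=0$, then $A_\lambda$ is a simple ring.
\end{thm}

\begin{proof}
Let $J\ne0$ be an ideal of $A_\lambda$ and set $M=A_\lambda/J$. This is a
Harish-Chandra bimodule, and $\V(M)\ne Y$ because $R$ is a domain. The
degree of $\lambda$ on any curve is purely imaginary, so
Proposition~\ref{curve} shows that $\Loc^{(2)}M=0$. On the other hand,
the period $(\lambda,-\lambda)$ on $X\times\overline X$ has real part
zero, which is nef. Applying Theorem~\ref{exact} to
$X\times\overline X$ gives $M\cong\Gamma(\Loc^{(2)}M)=0$. Hence
$J=A_\lambda$.
\end{proof}

\begin{thebibliography}{BeKu}

\bibitem[BG]{BG} V.~Baranovsky and V.~Ginzburg, \emph{Chern character of
quantizable sheaves}, preprint.

\bibitem[BB]{BB} A.~Beilinson and J.~Bernstein, \emph{Localisation de
$\mathfrak g$-modules}, C. R. Acad. Sci. Paris \textbf{292} (1981),
15--18.

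\bibitem[BeKu]{BeKu} G.~Bellamy and T.~Kuwabara, \emph{On deformation
quantizations of hypertoric varieties}, arXiv:1005.4645.

\bibitem[BBP]{BBP} R.~Bezrukavnikov, A.~Braverman and L.~Positselskii,
\emph{Gluing of abelian categories and differential operators on the
basic affine space}, J. Inst. Math. Jussieu \textbf{1} (2002), 543--557.

\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov
quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004).

\bibitem[BL]{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's
conjecture for quantized quiver varieties}, Invent. Math. \textbf{223}
(2021).

\bibitem[Bj]{Bj} J.-E.~Bj\"ork, \emph{Analytic $\cD$-Modules and
Applications}, Kluwer, Dordrecht, 1993.

\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot and B.~Webster,
\emph{Quantizations of conical symplectic resolutions I: local and global
structure}, Ast\'erisque \textbf{384} (2016), 1--73.

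\bibitem[BNT]{BNT} P.~Bressler, R.~Nest and B.~Tsygan,
\emph{Riemann--Roch theorems via deformation quantization I, II}, Adv.
Math. \textbf{167} (2002), 1--25 and 26--73.

\bibitem[DK]{DK} C.~Dodd and K.~Kremnizer, \emph{A localization theorem
for finite W-algebras}, arXiv:0911.2210.

\bibitem[Ga]{Ga} O.~Gabber, \emph{The integrability of the characteristic
variety}, Amer. J. Math. \textbf{103} (1981), 445--468.

\bibitem[GS]{GS} I.~Gordon and J.~T.~Stafford, \emph{Rational Cherednik
algebras and Hilbert schemes}, Adv. Math. \textbf{198} (2005).

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Symplectic singularities from the
Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[KR]{KR} M.~Kashiwara and R.~Rouquier, \emph{Microlocalization of
rational Cherednik algebras}, Duke Math. J. \textbf{144} (2008).

\bibitem[LS]{LS} T.~Levasseur and J.~T.~Stafford, \emph{Differential
operators and cohomology groups on the basic affine space}, in Studies in
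Lie Theory, Progr. Math. \textbf{243}, Birkh\"auser, 2006.

\bibitem[Lo1]{Lo1} I.~Losev, \emph{Isomorphisms of quantizations via
quantization of resolutions}, Adv. Math. \textbf{231} (2012).

\bibitem[Lo2]{Lo2} I.~Losev, \emph{Deformations of symplectic
singularities and orbit method for semisimple Lie algebras}, Selecta
Math. \textbf{28} (2022).

\bibitem[Lo3]{Lo3} I.~Losev, \emph{Localization theorems for quantized
symplectic resolutions}, preprint, 2021.

\bibitem[LMM]{LMM} I.~Losev, L.~Mason-Brown and D.~Matvieievskyi,
\emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem[MN1]{MN1} K.~McGerty and T.~Nevins, \emph{Derived equivalence
for quantum symplectic resolutions}, Selecta Math. \textbf{20} (2014).

\bibitem[MN2]{MN2} K.~McGerty and T.~Nevins, \emph{Compatibility of
$t$-structures for quantum symplectic resolutions}, Duke Math. J.
\textbf{165} (2016).

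\bibitem[Na]{Na} Y.~Namikawa, \emph{Poisson deformations and birational
geometry}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

\bibitem[NT]{NT} R.~Nest and B.~Tsygan, \emph{Deformations of symplectic
Lie algebroids, deformations of holomorphic symplectic structures, and
index theorems}, Asian J. Math. \textbf{5} (2001).

\bibitem[Ro]{Ro} P.~Roberts, \emph{Multiplicities and Chern Classes in
Local Algebra}, Cambridge Tracts in Math. \textbf{133}, Cambridge
University Press, 1998.

\bibitem[Ti]{Ti} A.~Tikaradze, \emph{Generic simplicity of quantum
Hamiltonian reductions}, arXiv:2007.03818.

\bibitem[Vo]{Vo} D.~A.~Vogan, \emph{Unitarizability of certain series of
representations}, Ann. of Math. \textbf{120} (1984), 141--187.

\end{thebibliography}

\end{document}
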